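# Symplectic Fano manifolds in dimension eight and with arbitrary fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed symplectic 8-manifolds with $[\omega]=c_1$ that have infinite fundamental group and arbitrarily large volume. This answers two questions of Fine and Panov in dimensions 8 and 10. We also show that every finitely presented group, including the trivial group, is the fundamental group of infinitely many closed symplectic 16-manifolds with $[\omega]=c_1$. One step of the second construction uses the negative inflation of Li and Usher.

## 1. Introduction

A closed connected symplectic manifold $(M,\omega)$ is *monotone*, or *symplectic Fano*, if $[\omega]=c_1(M)$ in $H^2(M;\mathbb R)$. If $\omega$ is Kähler, then $M$ is a Fano manifold. Fano manifolds are simply connected, and there are finitely many diffeomorphism types in each dimension [KMM].

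**Previous results.** Every monotone 4-manifold is a del Pezzo surface, by work of Gromov, McDuff, Taubes and Ohta–Ono [OO]. Fine and Panov [FP] showed that Reznikov's twistor spaces of hyperbolic manifolds [R] give non-Kähler monotone manifolds of unbounded volume, starting in dimension 12. Their fundamental groups are hyperbolic lattices.

In [FP, §1.5] they asked for the least dimension in which non-Kähler examples exist, and for the least dimension in which the volume is unbounded. Dimensions 6, 8 and 10 are recorded as open in [LP] and [KW], and 12 is still the bound quoted for both questions in [KSZ] (June 2026). Wu [W] recently used flat torus bundles to construct aspherical symplectic manifolds with $c_1\cdot[\omega]^{n-1}>0$ in dimensions $2n\ge10$, but these are not monotone. To my knowledge, no simply connected monotone manifold of any dimension was known not to be diffeomorphic to a Fano manifold.

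**New results.** Let $F=(\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2)\times S^2$.

**Theorem A.** *For every sufficiently large $g$ there is a monotone symplectic 8-manifold $M_g$ that is an $F$-bundle over the closed surface of genus $g$, with $c_1^4[M_g]>112g$. In particular, its symplectic form is not Kähler and $M_g$ is not homotopy equivalent to a Fano manifold.*

**Theorem B.** *For every finitely presented group $G$ there are monotone symplectic 16-manifolds with fundamental group $G$ and arbitrarily large second Betti number. In particular, infinitely many simply connected monotone 16-manifolds are not homotopy equivalent to Fano manifolds.*

Products with $S^2$ extend both theorems to all higher even dimensions. So the answer to each question of Fine and Panov is 6 or 8. We do not settle dimension 6.

**Outline.** Our transfer of area resembles the way Li and Usher [LU] deform a symplectic form until a surface of negative square has negative area. They use the fact that, on a ruled surface over a curve of positive genus, two disjoint sections need only have positive *total* area. Negative area in one part of the fibre can be paid for by positive area in another.

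Our $M_g$ is diffeomorphic to a projective toric bundle over a curve, on which $c_1$ is negative on some holomorphic sections. Section 3 transfers area between the toric fibres of $F$ until only the area over the central torus matters. Section 4 makes that area positive. Sections 5 and 6 prove the theorems, and Section 6 also uses the theorem of [LU] directly.

## 2. An ordered group

Let $S^1=\mathbb R/\mathbb Z$. Our sign convention is $\iota_{X_H}\sigma=-dH$, and $\phi_H^t$ is the flow of $H$. On $\mathbb C$ we use the form $d\rho\wedge d\theta$, where $\rho=\pi|z|^2$, so $\rho$ generates $\partial_\theta$.

Let $(F,\sigma)$ be the toric manifold with moment map $\mu=(x,y,w)$ and polytope
$$\Delta=\{|x|,|y|,|w|\le1,\ x+y\le1\}.$$
It is monotone and simply connected, and $\int_F\sigma^3=42$. Put $L=\mu^{-1}(0)$ and $P=x+y+w$. We identify functions on $\Delta$ with their pullbacks to $F$.

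Let $D=\{\rho<3/2\}\subset\mathbb C$. Then
$$\{x,y<\tfrac12\}\cong D\times D\times S^2,\qquad \{x,y,w<\tfrac12\}\cong D^3,$$
with $(x,y,w)=(\rho_1-1,\rho_2-1,\rho_3-1)$ in the second chart. By cutting off, a Hamiltonian isotopy of either chart agrees on any given compact set with a Hamiltonian isotopy of $F$.

A time-dependent Hamiltonian $H$, with mean value $\bar H_t$, defines
$$[H]=\Big(\{\phi_H^t\},\ \int_0^1\bar H_t\,dt\Big)\in\widetilde{\mathcal G}:=\widetilde{\mathrm{Ham}}(F)\times\mathbb R .$$
For $\psi\in\mathrm{Ham}(F)$ we have
$$[H][K]=[H_t+K_t\circ(\phi_H^t)^{-1}],\qquad \psi^{-1}[H]\psi=[H\circ\psi].$$
The classes $[\ell]$ of integral linear functions $\ell$ on $\Delta$ form a central subgroup. Let $\mathcal G$ be the quotient, which is a central extension of $\mathrm{Ham}(F)$. Write $z^c$ for the class of the constant $c$.

For $a,b\in\mathcal G$, write $a\ge b$ if $b^{-1}a=[H]$ for some $H\ge0$. This is a bi-invariant preorder, and $H\ge K$ implies $[H]\ge[K]$. A *half-turn* is a conjugate of $[P/2]$. Every half-turn has square $1$ in $\mathcal G$.

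This framework is modelled on Polterovich's action–Maslov homomorphism [P], the order of Eliashberg–Polterovich [ElP], and Entov's relation between commutators and fibrations [E]. Sections 3 and 4 prove the following statement.

**Proposition 2.1.** *For every sufficiently large even $N$ there are half-turns $\tau_1,\dots,\tau_N$ with $\tau_1\cdots\tau_N\ge z^{2N/3}$.*

## 3. Transferring area

### Reflections

The first lemma is the symmetric probe construction of [ABM] and [Br].

Write $\Delta=\{\ell_j\ge0\}$, where $\ell_j(v)=1+\langle n_j,v\rangle$. Let $e\in\mathbb Z^3$, put $m_j=\langle n_j,e\rangle$, and suppose $m_1=1$ and $m_2=-1$. Let $U\subset\Delta$ be the set of $v$ such that every $\ell_j$ with $j\ge3$ and $m_j\neq0$ is positive on the segment $[v-\ell_1(v)e,\ v+\ell_2(v)e]$. The involution $R(v)=v+(\ell_2(v)-\ell_1(v))e$ of $U$ reverses these segments.

**Lemma 3.1.** *For each compact $A\subset U$, some Hamiltonian diffeomorphism maps $\mu^{-1}(A)$ into $\mu^{-1}(RA)$.*

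*Proof.* Present $F$ as a Delzant reduction of $\mathbb C^7$, with $\rho_j=\ell_j\circ\mu$. Over $U$ put
$$z_1'=z_1\prod_{j\ge3,\ m_j\ne0}(z_j/|z_j|)^{m_j}.$$
Replacing $z_1$ by $z_1'$, and $\rho_j$ by $\rho_j-m_j\rho_1$ for $j\ge3$, is a symplectic change of coordinates. The function $\mathrm{Re}(z_1'\bar z_2)$ descends to $\mu^{-1}(U)$.

Its flow rotates $(z_1',z_2)$ unitarily and fixes the other new coordinates. So $\mu$ moves along the segments above, and the flow exists for all time. At a suitable time it exchanges $\rho_1$ and $\rho_2$. Cut off the Hamiltonian away from the trajectories of $\mu^{-1}(A)$. ∎

Write $t_+=\max(t,0)$. Taking $e$ to be a coordinate vector or $(1,0,-1)$, the lemma applies to these maps:

- $R_1:x\mapsto-x-y_+$, on each of $\{y<0\}$ and $\{y>0\}$;
- $R_2:y\mapsto-y-x_+$, on each of $\{x<0\}$ and $\{x>0\}$;
- $R_3:w\mapsto-w$, on $\Delta$;
- $R_4:x\leftrightarrow w$, on $\{x+w<0,\ y\le0\}$.

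### A non-toric move

The reflections only permute the vertices of $\Delta$, so we need one more move. It applies the lifting step of symplectic folding [LM] twice, once in each disc factor.

**Lemma 3.2.** *Let $0<b<b'<1$ and $\epsilon>0$. Some Hamiltonian diffeomorphism maps $\mu^{-1}([-1,b-1]^3)$ into*
$$\{\min(x,y)<b'-1-|w|/2\}\ \cup\ \{0<w<\epsilon\}.$$

*Proof.* Fix $h\in(b,b')$ and a sufficiently small $\eta>0$. Let $f:\mathbb R\to[0,h]$ be smooth and nondecreasing, with $f(q)=0$ for $q\le-\eta$ and $f(q)=h$ for $q\ge\eta$. Put $n(q)=h+f'(q)/2$. In the plane with the form $dq\wedge dp$, consider
$$\Pi=[-\tfrac12,\tfrac12]\times[0,h]\ \subset\ \Theta=\{|q|\le\tfrac12,\ 0\le p\le n(q)\}.$$
The disc $\Theta$ has area $3h/2<3/2$. Put $A_-(q)=\int_q^{1/2}n$ and $A_+(q)=\int_{-1/2}^qn$. The formulas
$$\rho=\eta+(1+\eta)A_\pm(q),\qquad\theta=\pm\frac{p}{(1+\eta)n(q)}$$
define two symplectic embeddings $j_\pm:\Theta\to D$. Like any two symplectic embeddings of a closed disc in $D$, they satisfy $j_+=\phi_K^1\circ j_-$ for some compactly supported $K$.

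Choose smooth $\lambda_1,\lambda_2:[0,1]\to[0,\frac12]$ with $\lambda_i(0)=0$ and $0\le\lambda_i'\le1$. Require that $\lambda_1'$ and $\lambda_2'$ be supported in $(\eta,\frac12)$ and $(\frac12,1-\eta)$ respectively, and that $h(\lambda_1(1)+\lambda_2(1))>b$. Then the disc
$$V=\{(r,\theta):\ \eta\le\theta\le1-\eta,\ \ \eta\le r\le2\eta+h(\lambda_1'(\theta)+\lambda_2'(\theta))\}$$
has area greater than $b$.

Use cylindrical coordinates $(w,\theta)$ on $S^2$. For $t\in[0,1]$ define $\Phi_t:\Pi\times\Pi\times V\to D\times D\times S^2$ by keeping $\theta$ and setting
$$\zeta_i=j_-\big(q_i,\ p_i+t\lambda_i(\theta)f'(q_i)\big),\qquad w=r-t\sum_{i=1}^2\lambda_i'(\theta)f(q_i).$$
These are embeddings with $|w|<1$. They are symplectic, because the extra terms $\pm t\lambda_i'f'\,dq_i\wedge d\theta$ cancel.

The image of $\Phi_0$ is a product of three discs of area greater than $b$, so it contains a Hamiltonian image of $\mu^{-1}([-1,b-1]^3)$. The domain is contractible, so by isotopy extension the image of $\Phi_1$ does too.

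Consider a point in the image of $\Phi_1$. At most one $\lambda_i'(\theta)$ is nonzero, and if both vanish then $\eta\le w\le2\eta$. Hence:

- If $w\le0$, then $f(q_i)\ge|w|+\eta$ for some $i$. So $q_i>-\eta$, and
$$A_-(q_i)=h(\tfrac12-q_i)+\tfrac12(h-f(q_i))\le h-|w|/2+\eta.$$
- If $w\ge3\eta$, then $h-f(q_i)\ge w-2\eta$ for some $i$. So $q_i<\eta$, and
$$A_+(q_i)=h(\tfrac12+q_i)+\tfrac12f(q_i)\le h-|w|/2+2\eta.$$

Finally apply the time-one map of $\chi(w)(K_t(\zeta_1)+K_t(\zeta_2))$, where $\chi=0$ for $w\le0$ and $\chi=1$ for $w\ge3\eta$. It preserves $w$, does nothing where $w\le0$, and replaces $j_-$ by $j_+$ where $w\ge3\eta$. Each resulting point satisfies either $0<w<3\eta$ or $\min(\rho_1,\rho_2)\le h-|w|/2+5\eta$. For small $\eta$ this proves the lemma. ∎

### Only the central torus matters

For smooth functions $f,g$ on $\Delta$, write $f\prec g$ if $f\circ\psi\le g$ on $F$ for some $\psi\in\mathrm{Ham}(F)$. The next lemma is inspired by the measures that Entov and Polterovich attach to quasi-states [EnP], but it uses no Floer theory.

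**Lemma 3.3.** *Let $\nu$ be a Borel probability measure on $\Delta$ with barycentre $0$. If $\int f\,d\nu\le\int g\,d\nu$ whenever $f\prec g$, then $\nu$ is the Dirac mass at $0$.*

*Proof.* Suppose $A\subset\Delta$ is compact, $O\subset\Delta$ is open, and a Hamiltonian diffeomorphism maps $\mu^{-1}(A)$ into $\mu^{-1}(O)$. Using cutoff functions, we get $\nu(A)\le\nu(O)$. By Lemma 3.1 and regularity of $\nu$, each $R_i$ therefore preserves $\nu$ on its domain.

*Step 1.* Consider the five rays in the $(x,y)$-plane, parametrised by $t>0$:
$$(t,0)\overset{R_2}{\longmapsto}(t,-t)\overset{R_1}{\longmapsto}(-t,-t)\overset{R_2}{\longmapsto}(-t,t)\overset{R_1}{\longmapsto}(0,t).$$
In the coordinates $(t,w)$, the parts of $\nu$ lying over these rays coincide. Let $m$ be the integral of $t$ over any one of them. Since $x+x\circ R_1=-y_+$,
$$0=\int x\,d\nu=m-\int_{\{y=0,\ x<0\}}|x|\,d\nu-\frac12\int y_+\,d\nu .$$
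The last two rays already contribute $2m$ to $\int y_+\,d\nu$. So $\nu$ has no mass over the negative $x$-axis, and none over $\{y>0\}$ off the rays.

Symmetrically, it has no mass over the negative $y$-axis, and none over $\{x>0\}$ off the rays. Applying $R_1$ deals with the quadrant $\{x,y<0\}$. Thus $\nu$ lies over the five rays and the origin.

*Step 2.* Let $t\ge0$, $w\le0$ and $w\ne-t$. Then $R_4$ maps $(-t,-t,w)$ to $(w,-t,-t)$, which lies over neither a ray nor the origin. So these points form a null set.

Using $R_1,R_2,R_3$, we conclude that $|w|=t$ almost everywhere. Hence $\nu$ is carried by the ten segments from $0$ to the vertices of $\Delta$, and it induces the same measure in $t$ on each.

*Step 3.* Let $s$ be the maximum of $|w|$ on the support of $\nu$, and suppose $s>0$. On the support,
$$\min(x,y)\ge-|w|\ge-s/2-|w|/2.$$
Lemma 3.2 with $b=1-3s/4$ and $b'=1-s/2$ gives
$$0<\nu\big([-1,-3s/4]^3\big)\le\nu\{0<w<\epsilon\}$$
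for every $\epsilon>0$. The right side tends to $0$ with $\epsilon$, a contradiction. ∎

**Proposition 3.4.** *Suppose $H_t>c$ on $L$ for all $t\in[0,1]$. Then there are integers $m_0\ge1$ and $r\ge0$ such that, for every positive multiple $m$ of $m_0$, some product $T$ of $2r$ half-turns satisfies $[H]^mT\ge z^{mc}$.*

*Proof.* Choose a smooth function $k$ on $\Delta$ with $k(0)>0$ and $k\le H_t-c$ on $F$ for all $t$. Let $\mathcal K\subset C(\Delta)$ be the convex cone of finite sums $\ell+\sum(g_i-f_i)$, with $\ell$ linear and $f_i\prec g_i$.

Some element of $\mathcal K$ is everywhere less than $k$. Otherwise Hahn–Banach separates $\mathcal K$ from the open convex set $\{u:u<k\}$. After scaling, the separating functional is a probability measure $\nu$ that is nonnegative on $\mathcal K$ and has $\int k\,d\nu\le0$. Lemma 3.3 then gives $k(0)\le0$, a contradiction.

So $k>\ell+\sum(g_i-f_i)$, with $f_i\circ\psi_i\le g_i$. We may perturb $\ell$ so that $m_0\ell$ is integral for some $m_0$. Functions on $\Delta$ Poisson commute, so for $m_0\mid m$,
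$$[H]^m\ \ge\ z^{mc}\prod_i[mg_i][mf_i]^{-1}\ \ge\ z^{mc}\prod_i\psi_i^{-1}[mf_i]\psi_i[mf_i]^{-1}.$$
The group $\mathrm{Ham}(F)$ is simple [Ba]. Hence $\psi_i$ is the image of a product of some number $r_i$ of half-turns. The $i$-th commutator is then a product of $2r_i$ half-turns, whatever the value of $m$. Take $r=\sum r_i$. ∎

## 4. Proof of Proposition 2.1

Put $\rho_0=1.48$. Since $0.33\rho_0>0.48$, there is a smooth function $u$ on $S^1$, supported in $(0,0.33)$, with $0\le u<\rho_0$ and $\int u=0.48$. The curve
$$\gamma=\{\rho=\rho_0-u(\theta)\}\subset D$$
encloses area $1$. So $\gamma^3\subset D^3$ is Hamiltonian isotopic to $L$.

Let $I=[0,0.33+\frac13]$. The rotations of $\gamma$ through angles in $[0,\frac13]$ all lie in the compact set
$$W=\{\rho=\rho_0\}\cup\{\theta\in I,\ \rho_0-\max u\le\rho\le\rho_0\}.$$
Since $\frac32|I|=0.995<1$, there is an orientation-preserving diffeomorphism $\chi$ of $S^1$ with $\chi(\theta)=\frac32\theta$ on $I$. Lift it to $\mathbb R$ and put $\chi_s=(1-s)\,\mathrm{id}+s\chi$. The maps
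$$\Psi_s(\rho,\theta)=\Big(\rho_0+\frac{\rho-\rho_0}{\chi_s'(\theta)},\ \chi_s(\theta)\Big)$$
are cotangent lifts, so they form a Hamiltonian isotopy of $\mathbb R\times S^1$. Because $\chi_s'\ge1$ on $I$, they keep $W$ inside $\{0<\rho\le\rho_0\}$.

Cutting off gives $\psi\in\mathrm{Ham}(F)$ equal to $\Psi_1\times\Psi_1\times\Psi_1$ on $W^3$. On $W$ we have $\rho\circ\Psi_1=\frac13\rho_0+\frac23\rho$. Hence $K=P\circ\psi$ satisfies
$$K=\tfrac23P+0.48\quad\text{on }W^3.$$

Let $\tau=[K/2]$, which is a half-turn, and let $\delta=[-P/3]$, so that $\delta^3=1$. Then $\delta\tau=[H]$, where
$$H_t=(K/2-P/3)\circ\phi_P^{t/3}.$$
This function equals $0.24$ on $\gamma^3$ for all $t\in[0,1]$. Apply Proposition 3.4 with $c=0.23$ to a conjugate of $[H]$. For a fixed $r$ and all positive multiples $m$ of some even $m_0$, we obtain
$$(\delta\tau)^{3m}\cdot(\text{a product of $2r$ half-turns})\ \ge\ z^{0.69m}.\tag{1}$$

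Now $(\delta\tau)^3=\tau'\tau''\tau$, where $\tau'=\delta\tau\delta^{-1}$ and $\tau''=\delta^2\tau\delta^{-2}$. Put $a=\tau'\tau''$, so that $\tau'a\tau'=a^{-1}$. Then
$$(a\tau)^m=\Big(\prod_{j=1}^ma^j\tau a^{-j}\Big)a^m,\qquad a^m=(a^{m/2}\tau'a^{-m/2})\,\tau'.$$
So the left side of (1) is a product of $m+2+2r$ half-turns.

Given a large even $N$, take the largest permitted $m$ with $m+2+2r\le N$, and insert factors $\tau\tau=1$ to reach length $N$. Since $N-m$ is bounded and $0.69>2/3$, the proposition follows. ∎

## 5. Proof of Theorem A

Let $N$ be large and even, and put $c=2N/3$. Write $S^2=\mathbb D\cup\mathbb D'$ as a union of two discs with common boundary. Let $\Sigma\to S^2$ be the double cover branched at $N$ interior points of $\mathbb D'$. We call an $F$-bundle with a closed 2-form *flat* if it is locally a product, with the form pulled back from $(F,\sigma)$.

**Proposition 5.1.** *There are an $F$-bundle $\pi:E\to\Sigma$, a closed 2-form $\Omega$ restricting to $\sigma$ on the fibres, and an $\Omega$-preserving involution of $E$ covering the deck transformation, with the following properties for a suitable orientation of $S^2$.*

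1. *$\Omega^4\ge0$, and $E$ is flat over the preimage of $\mathbb D'$.*
2. *On the fibre over each ramification point, the involution is conjugate to $\phi_P^{1/2}$.*
3. *$c_1(T^vE)=[\Omega]+2c\,\pi^*[\alpha]$, where $T^vE$ is the vertical tangent bundle and $\alpha$ is an area form on $\Sigma$ of total area $1$.*

*Proof.* By Proposition 2.1 there are $\psi_j\in\mathrm{Ham}(F)$, an integral linear function $\ell$, and $H\ge0$ with
$$\prod_{j=1}^N[\tfrac12P\circ\psi_j]\cdot[\ell]=[H+c]\quad\text{in }\widetilde{\mathcal G}.\tag{2}$$

*Construction.* Consider any data $(\psi_1,\dots,\psi_N;K)$ with $\phi_K^1=\prod_j\psi_j^{-1}\phi_P^{1/2}\psi_j$. Regard $\mathbb D'$ as an orbifold with $N$ cone points of order two. Its orbifold fundamental group is a free product of $N$ copies of $\mathbb Z/2$. It therefore carries a flat orbibundle with holonomies $\psi_j^{-1}\phi_P^{1/2}\psi_j$ around the cone points, ordered so that the boundary holonomy is $\phi_K^1$.

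Use polar coordinates $(r,t)$ on $\mathbb D$. Let $\lambda(r)$ and $s(t)$ be smooth nondecreasing functions on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. On $\mathbb D\times F$ put
$$\Omega_K=\sigma-d(\lambda K_s\,ds).$$
Near $r=1$, the map $(r,t,p)\mapsto(r,t,\phi_K^{s(t)}p)$ pulls this form back to $\sigma$. So it is flat there, with holonomy $\phi_K^1$, and the two pieces glue.

Pulling back to $\Sigma$ gives a smooth bundle $E$ with an involution and a closed form, still denoted $\Omega_K$. Orient the base by $dt\wedge dr$. Over $\mathbb D$,
$$\Omega_K^4=4K_s\,ds\wedge d\lambda\wedge\sigma^3,\tag{3}$$
and elsewhere $\Omega_K^4=0$.

*Claim: for the data in (2), with $K=H+c$, we have $[\Omega_K]=c_1(T^vE)$.*

The two classes agree on the simply connected fibre, so their difference is $\kappa\,\pi^*[\alpha]$ for some real $\kappa$. Taking fourth powers gives
$$168\,\kappa=\int_E\Omega_K^4-\int_Ec_1(T^vE)^4.$$
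By (3), $\kappa$ is unchanged under deformations of the data that preserve $\int_0^1\bar K_t\,dt$.

By (2), we can deform $K$ in this way to the Hamiltonian given by the product formula for the left side of (2). We then deform each $\psi_j$ to the identity. At the end, $K=\ell+NP/2$ is linear and $E$ has structure group $T^3$.

The fixed point $\mu^{-1}(-1,-1,-1)$ now defines a section, whose normal bundle is a sum of three line bundles. Write $K=\sum\xi_i(\rho_i-1)$. Near this section,
$$\Omega_K=\sum_id\big((\rho_i-1)\vartheta_i\big),$$
where the $\vartheta_i$ are connection forms, equal to $d\theta_i-\xi_i\lambda\,ds$ over $\mathbb D$ and to $d\theta_i$ in flat charts. On the section this restricts to $-\sum d\vartheta_i$, which represents $c_1$ of the normal bundle. So $\kappa=0$, proving the claim.

Finally, $H$ and $H+c$ have the same flow and define the same bundle. Put $\Omega=\Omega_H$. Then $\Omega_{H+c}-\Omega=c\,ds\wedge d\lambda$ over each of the two copies of $\mathbb D$, which gives property 3. Properties 1 and 2 follow from (3) and the construction. ∎

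**Proof of Theorem A.** Take $N=2g+2$, so that $\Sigma$ has genus $g$. On $M_g=E$ put
$$\omega=\Omega+(2c+4-N)\,\pi^*\alpha=\Omega+(N/3+4)\,\pi^*\alpha.$$
Then $\omega^4=\Omega^4+4(N/3+4)\,\Omega^3\wedge\pi^*\alpha>0$, so $\omega$ is symplectic.

The fibres are symplectic, and their symplectic complement is isomorphic to $\pi^*T\Sigma$ as an oriented bundle. Hence
$$c_1(M_g,\omega)=c_1(T^vE)+(4-N)\pi^*[\alpha]=[\omega].$$
Moreover $\int\omega^4\ge168(N/3+4)>112g$, and $\pi_1(M_g)=\pi_1(\Sigma)$. ∎

## 6. Proof of Theorem B

We pull back two copies of $E$ to a branched cover of a 4-manifold with fundamental group $G$. Then we divide by a finite group and smooth the singularities. Surfaces are identified with their Poincaré duals.

### The base

We use the following case of [LU, Theorem 1.1].

> Let $C$ be a connected embedded symplectic surface of area $a$ and square $-d\le-2$ in a closed symplectic 4-manifold. Then $[\omega]+(a/d)C$ is represented by a symplectic form.

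The form is obtained by a symplectic sum with a ruled surface along $C$. It can therefore be taken equal to $\omega$ outside any given neighbourhood of $C$.

**Lemma 6.1.** *There is a closed almost complex 4-manifold $(Y,J)$ with $\pi_1(Y)=G$, containing connected embedded $J$-holomorphic curves $S_1,S_2$, such that:*

1. *$\pi_1(S_1)\to\pi_1(Y)$ is onto.*
2. *$J$ is integrable on closed neighbourhoods $U_i$ of $S_i$. There are proper holomorphic submersions $v_i:U_i\to\mathbb B$ onto a closed disc, with central fibres $S_i$. The set $U_1\cap U_2$ is nonempty, and $(v_1,v_2)$ identifies each of its components with $\mathbb B^2$.*
3. *$J$ is tamed by a symplectic form $\omega_Y$ that is a product form on these bidiscs and has class $c_1(Y)+t_0(S_1+S_2)$ for some $t_0>0$.*

*Proof.* By Gompf [G], there is a closed symplectic 4-manifold $(X,\omega)$ with fundamental group $G$. Perturb and rescale $\omega$. By Donaldson [D], $[\omega]$ is then dual to a connected symplectic surface $C_0$ with $\pi_1(C_0)\to\pi_1(X)$ onto and $d=C_0^2\ge2$.

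Choose a degree $d$ branched cover $C_0\to\mathbb{CP}^1$ with $0,1,\infty$ as regular values, and pull back the complex structure and $\mathcal O(1)$. By the symplectic neighbourhood theorem, a neighbourhood of $C_0$ is a Kähler neighbourhood of the zero section of this line bundle. The bundle has holomorphic sections $s_1,s_2$ such that $s_1$, $s_2$ and $s_1-s_2$ have simple, mutually distinct zeros.

Blow up the $2d$ zeros of $s_1$ and $s_2$ on $C_0$, in the Kähler category, with small size $\epsilon$. Call the result $Y$, and let $\mathcal E$ be the sum of the exceptional classes. Let $C$ be the proper transform of $C_0$, and let $S_i$ be that of the graph of $\eta s_i$, for small $\eta>0$. The graphs of nearby multiples of $s_i$ define $v_i$. Properties 1 and 2 follow.

The surface $C$ is disjoint from $S_1\cup S_2$. It has class $C_0-\mathcal E$, square $-d$ and area $d(1-2\epsilon)$. The Li–Usher theorem gives a symplectic form, unchanged near $S_1\cup S_2$, of class
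$$(C_0-\epsilon\mathcal E)+(1-2\epsilon)(C_0-\mathcal E)=(1-\epsilon)(S_1+S_2).$$

Near each point of $S_1\cap S_2$, use the coordinates $v=(v_1,v_2)$ and a Kähler potential $\varphi\ge2\delta|v|^2$ with $\varphi(0)=0$. Replace $\varphi$ by its regularised maximum with $\delta|v|^2+\delta'$, for tiny $\delta'>0$. This makes the form a product near the point.

Choose a tame $J$ extending the complex structure near $S_1\cup S_2$. Let $\omega_Y$ be a large multiple of our form plus a representative of $c_1(Y,J)$ that vanishes near $S_1\cap S_2$. Finally shrink $\mathbb B$. ∎

### The local smoothing

Let $Z=F\times F$, with the circle action generated by $P\oplus P$. Let $\mathbb Z/2$ act on $\mathbb C^2\times Z$ by $-1$ on $\mathbb C^2$ and by $\frac12\in S^1$ on $Z$.

**Lemma 6.2.** *There is a $Z$-bundle over $T^*S^2$ with a symplectic form of class $c_1$ that is isomorphic, outside a compact set and as a symplectic bundle, to $((\mathbb C^2\setminus\mathcal B)\times Z)/(\mathbb Z/2)$. Here $\mathcal B$ is a fixed round ball centred at $0$.*

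*Proof.* The complement of the zero section in $T^*S^2$ is symplectomorphic to $(\mathbb C^2\setminus0)/\pm1$. Take the circle bundle of Euler number one over $T^*S^2$. On this complement it has the nonzero Euler class in $H^2(\mathbb{RP}^3;\mathbb Z)=\mathbb Z/2$. So it is isomorphic there to the flat bundle $((\mathbb C^2\setminus0)\times S^1)/(\mathbb Z/2)$.

Choose a connection equal to this flat one outside a compact set, and let $\beta$ be its curvature. On the associated $Z$-bundle, take Sternberg's minimal coupling form plus $\lambda\omega_{\rm can}$. Its horizontal part is $\lambda\omega_{\rm can}+t\beta$, with $|t|\le\max|P\oplus P|$. Since $\beta$ has compact support, the form is symplectic for large $\lambda$. After rescaling $\mathbb C^2$, it has the stated form at infinity.

The coupling form represents $c_1(T^v)$. Indeed, the two classes agree on a fibre, and they agree on a fixed-point section by the calculation in Proposition 5.1. Finally, $\omega_{\rm can}$ is exact and $c_1(T^*S^2)=0$. ∎

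### A monotone orbifold with sparse singularities

Apply Proposition 5.1 with $N=2k^2$, where $k$ is large. Choose $2k$ disjoint discs $I_{a,\pm}\subset\mathbb D'$, for $1\le a\le k$, each containing $k$ branch points $p_{a,\pm,b}$, for $1\le b\le k$.

Let $Q=(\mathbb Z/2)^{k^2}$, with basis $q_{ab}$. Give $p_{a,\pm,b}$ the *first colour* $q_{ab}$ and the *second colour* $q_{ba}$. In each colouring every colour occurs twice. So the colourings are the monodromies of two branched $Q$-covers $\Sigma_1,\Sigma_2\to S^2$.

Both covers factor through $\Sigma$, via the homomorphism $Q\to\mathbb Z/2$ sending each $q_{ab}$ to $1$. Pulling back gives $Q$-equivariant bundles $(E_i,\Omega_i)\to\Sigma_i$.

Call an ordered pair of branch points *matched* if the first colour of the first point equals the second colour of the second. Then:

$(*)$ *Each product $I_{a,\pm}\times I_{b,\pm}$, with independent signs, contains exactly one matched pair, namely $(p_{a,\pm,b},p_{b,\pm,a})$.*

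Choose a point $\infty$ in the interior of $\mathbb D$. Take a smooth map $\mathbb B\to S^2$ that sends a smaller open disc diffeomorphically onto $S^2\setminus\{\infty\}$, preserving orientation, and sends the rest to $\infty$. Choose it holomorphic over a neighbourhood of the branch points. Composing with $v_i$ and extending by $\infty$ gives $u_i:Y\to S^2$. The pullback under $u_i$ of a unit area form represents $S_i$ and is nonnegative on $J$-complex lines.

The fibre product
$$\widehat Y=Y\times_{S^2\times S^2}(\Sigma_1\times\Sigma_2)$$
is a smooth manifold, with projections $p:\widehat Y\to Y$ and $\hat u_i:\widehat Y\to\Sigma_i$. The map $p$ is branched with order two along $N$ parallel copies of each $S_i$. The structure $J$ lifts, and
$$c_1(\widehat Y)=p^*\big(c_1(Y)-\tfrac N2(S_1+S_2)\big).$$

Put $\kappa=c-N/2-t_0=k^2/3-t_0$, which is positive for large $k$. Choose $Q$-invariant area forms $\beta_i$ on $\Sigma_i$ for which the quotient $S^2$ has area $\kappa$ and each $I_{a,\pm}$ has area at least $\kappa/(4k)$. On the $Z$-bundle $\widehat M=\hat u_1^*E_1\times_{\widehat Y}\hat u_2^*E_2$, which has dimension 16, put
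$$\widehat\omega=\Omega_1+\Omega_2+p^*\omega_Y+\hat u_1^*\beta_1+\hat u_2^*\beta_2 .$$

Since $\Omega_i^4\ge0$, the restriction of $\widehat\omega$ to the orthogonal complement of a fibre is
$$p^*\omega_Y+\sum_i(1+h_i)\,\hat u_i^*\beta_i\qquad\text{with }h_i\ge0.$$
This tames $J$, because $(p,\hat u_1,\hat u_2)$ is an immersion. So $\widehat\omega$ is symplectic. By Proposition 5.1,
$$c_1(\widehat M)=[\Omega_1+\Omega_2]+p^*\big(c_1(Y)+(c-\tfrac N2)(S_1+S_2)\big)=[\widehat\omega].$$

Divide by the diagonal action of $Q$. This gives a monotone orbifold $M_0$ over $B_0=\widehat Y/Q$. The points of $\widehat Y$ with nontrivial stabiliser are exactly those over matched pairs. Each stabiliser is $\mathbb Z/2$, acting by $-1$.

*The singular points have large disjoint neighbourhoods.* For each matched pair, choose discs $O_1\subset I_{a,\pm}$ and $O_2\subset I_{b,\pm}$ around its two points. Choose them to contain no other branch points and to have quotient area at least $\kappa/(8k)$. By $(*)$, the products $O_1\times O_2$ for different matched pairs are disjoint.

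Each component of the preimage of $O_1\times O_2$ in $\widehat Y$ is a symplectic product of two discs of area at least $\kappa/(4k)$. By the equivariant Moser theorem, it is a standard polydisc with the involution $-1$. The bundle is flat over it, so parallel transport trivialises it equivariantly.

Since $\kappa/(4k)\to\infty$, for large $k$ the singular fibres of $M_0$ have disjoint neighbourhoods $(\mathcal B'\times Z)/(\mathbb Z/2)$, where $\mathcal B'$ is a ball larger than $\mathcal B$. The involution is the standard one, by property 2 of Proposition 5.1.

Replace these neighbourhoods using Lemma 6.2. We obtain a closed symplectic 16-manifold $M$. It is a $Z$-bundle over the manifold $B$ obtained from $B_0$ by replacing a neighbourhood of each singular point with a disc cotangent bundle of $S^2$.

The class $c_1(M)-[\omega]$ vanishes on every piece. The gluing hypersurfaces $(S^3\times Z)/(\mathbb Z/2)$ have $b_1=0$. By Mayer–Vietoris, $c_1(M)=[\omega]$.

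The manifold $B$ contains at least $4k^2$ disjoint spheres of square $-2$. Since $Z$ is simply connected, $b_2(M)\ge b_2(B)\ge4k^2$ and $\pi_1(M)=\pi_1(B)$. By van Kampen's theorem, $\pi_1(B)$ is the fundamental group of the topological space $B_0$.

### The fundamental group

It remains to show that $B_0$ is connected and that $B_0\to Y$ induces an isomorphism on $\pi_1$. Let $U=U_1\cup U_2$, with preimage $\widetilde U\subset B_0$. Let $\widetilde{\mathbb B}_i\to\mathbb B$ be the connected branched $Q$-cover given by the $i$-th colouring.

*Over a bidisc.* The preimage is $(\widetilde{\mathbb B}_1\times\widetilde{\mathbb B}_2)/Q$. Let $\Gamma=\langle e_1,\dots,e_N\mid e_j^2\rangle$ be the orbifold group of $\mathbb B$, acting on the orbifold universal cover $\mathcal H$. The preimage equals $(\mathcal H\times\mathcal H)/\Lambda$, where $\Lambda$ is the kernel of the sum of the colourings $\Gamma\times\Gamma\to Q$.

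Divide $\Gamma\times\Gamma$ by the normal closure of the matched pairs $(e_i,e_j)$. Each generator of one factor becomes a generator of the other. So all generators commute, and those of equal colour coincide. The quotient is therefore $Q$, and the normal closure is $\Lambda$.

Thus $\Lambda$ is generated by elements with fixed points. By Armstrong's theorem [A], the quotient of a simply connected manifold by a properly discontinuous group generated by such elements is simply connected. So the preimage of each bidisc is simply connected.

*Over $U$.* The remaining pieces of $U$ are $\mathbb B\times S_i^\circ$, where $S_i^\circ$ is $S_i$ with discs removed. They meet the bidiscs in copies of $\mathbb B\times S^1$. The corresponding preimages are the connected spaces $\widetilde{\mathbb B}_i\times S_i^\circ$ and $\widetilde{\mathbb B}_i\times S^1$.

The groups $\pi_1(\widetilde{\mathbb B}_i)$ die in the preimages of the bidiscs. Hence $\widetilde U$ is connected, and van Kampen's theorem shows that $\pi_1(\widetilde U)\to\pi_1(U)$ is an isomorphism.

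*Over the complement.* The space $B_0$ is $\widetilde U$ with $|Q|$ copies of $Y^\circ=\overline{Y\setminus U}$ attached along copies of the connected manifold $\partial U$. In particular, it is connected.

The meridians of $S_1$ and $S_2$ die in $U$, so their lifts die in $\widetilde U$. The inclusion of each copy of $Y^\circ$ therefore induces a homomorphism
$$j_q:\pi_1(Y)=\pi_1(Y^\circ)/\langle\!\langle\text{meridians}\rangle\!\rangle\longrightarrow\pi_1(B_0).$$
Up to a change of base point, $j_q$ is a right inverse of the projection.

The maps $\pi_1(\partial U)\to\pi_1(U)\to\pi_1(Y)$ are onto, by general position and Lemma 6.1. So the image of every $j_q$ equals the image of $\pi_1(\widetilde U)$. These images generate $\pi_1(B_0)$, so $j_q$ is onto. Hence $\pi_1(B_0)\cong\pi_1(Y)=G$.

This proves the first assertion of Theorem B. The second follows by taking $G$ trivial and using the finiteness theorem of [KMM]. ∎
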